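\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem,stmaryrd}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\oG}{\overline G}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\exc}{\mathrm{exc}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\bent}{\mathrm{bent}}
\newcommand{\lb}{\llbracket}
\newcommand{\rb}{\rrbracket}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

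\title[Sharpness of the depinning transition]{Sharpness of the depinning transition\\ for non-integrable half-space directed polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kardar predicted that a directed polymer in a random half-plane is bound to an attractive wall above a critical attraction, and is expelled from the wall below it. We prove this dichotomy for a class of non-integrable models: polymers with Gaussian steps in a finite-range potential, with arbitrary i.i.d.\ wall weights having all moments. The result holds at every temperature, including zero, and for every strength of the disorder. Let $h_c$ be the attraction at which the wall starts to increase the limiting free energy. For every $h<h_c$, the expected number of contacts with the wall is bounded in the length $n$, the wall changes the free energy by $O(1)$, and the midpoint lies at a superdiffusive distance from the wall. At $h_c$ the expected number of contacts grows at least as a power of $n$. Above $h_c$ it grows linearly, and the excess free energy is bounded below by a power of $h-h_c$. The proof uses no exact formulas and no hypothesis on scaling exponents.
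\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction, main results, and proof ideas}

A directed polymer near an attractive hard wall has two ways to gain energy. It can stay at the wall, or it can leave in search of favorable regions of the bulk environment. Kardar \cite{Kar85} predicted that this competition produces a single depinning transition, between a bound phase and an unbound phase in which the attraction is invisible at large scales.

For integrable models the transition is understood in great detail. The zero temperature theory begins with Baik--Rains \cite{BR01}. The half-space log-Gamma polymer is treated in \cite{BW23,IMS22,BCD24,DZ24}. Recent advances include the half-space directed landscape of Dauvergne--Zhang \cite{DZ26} and the near-boundary limits of Das--Dimitrov--Yang \cite{DDY26}. These results concern special choices of the bulk and wall weights.

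Without integrability, the natural definition of the critical point $h_c$ is thermodynamic: it is the attraction beyond which the limiting free energy exceeds that of the bulk. Ginsburg \cite{Gin23} calls this strict inequality \emph{LLN separation}. He proved, for lattice models with general weights, that it implies pinning and Gaussian fluctuations. His theorem describes the polymer for $h>h_c$.

The other half of Kardar's prediction is a problem of a different kind. For $h<h_c$ the definition says only that the number of contacts is $o(n)$. There is no gap between two laws of large numbers to exploit, and the definition leaves room for an intermediate phase, in which the polymer returns to the wall many times without increasing the limiting free energy. Excluding such a phase is the analogue of the sharpness theorem for percolation \cite{Men86,AB87}. When the disorder is confined to the wall, the delocalized phase has been studied in \cite{GT05,Mou12,AZ14}. There the weight of an excursion is an explicit power of its length. With bulk disorder it is the exponential of a fluctuating free energy, whose order of magnitude is not given in advance.

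In this paper we prove sharpness for a class of non-integrable half-space polymers, with no smallness assumption.

\subsection{Model}\label{sec:model}
We use polymers with Gaussian steps, as in \cite{Pet00,Mej04,BL19}. Write $\R_+=[0,\infty)$ and $\lb a,b\rb=[a,b]\cap\Z$. Let $(\mathsf N_t)_{t\in\Z}$ be independent white noises on $\R$, and define the \emph{environment}
\[
\om_t(x)=\varphi(\zeta_t(x)),\qquad \zeta_t(x)=\int\rho(x-y)\,\mathsf N_t(dy).
\]
We call $\om_t$ the \emph{row} at time $t$. Our assumptions are as follows.
\begin{enumerate}[label=(\alph*)]
\item $\rho\ge0$ is even, Lipschitz, supported in $[-\frac12,\frac12]$, and $\int\rho^2=1$.
\item $\varphi\in C^2(\R)$, $\varphi'>0$, and $\varphi',\varphi''$ are bounded.
\item The \emph{wall weights} $(Y_t)_{t\in\Z}$ are i.i.d., independent of $\om$, and have all moments finite.
\end{enumerate}
Thus $\om$ may be Gaussian or bounded, and $Y$ may be constant. Subtracting a constant from $\om$ and $Y$, we assume that $\E\om_t(x)=0$.

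Fix an inverse temperature $\beta\in(0,\infty]$, with $\beta^{-1}=0$ if $\beta=\infty$. To treat all temperatures together, write
\[
\bigoplus_x f(x)=\beta^{-1}\log\int e^{\beta f(x)}\,dx\quad(\beta<\infty),\qquad
\bigoplus_x f(x)=\sup_x f(x)\quad(\beta=\infty).
\]
We use Lebesgue measure for continuous variables and counting measure for discrete ones. For an interval $I$, integers $s<t$ and $x,y\in\R$, the \emph{free energy} is
\[
G_I(x,s;y,t)=\bigoplus_{\pi_{s+1},\dots,\pi_{t-1}\in I}
\Big[\sum_{u=s+1}^{t-1}\om_u(\pi_u)-\frac12\sum_{u=s}^{t-1}(\pi_{u+1}-\pi_u)^2\Big],
\qquad \pi_s=x,\ \pi_t=y.
\]
We call the subtracted term the \emph{kinetic energy}. Abbreviate $G=G_\R$, $G_+=G_{\R_+}$, and
\[
G_n=G(0,0;0,n),\qquad G^\exc(s,t)=G_+(0,s;0,t),\qquad G_n^\exc=G^\exc(0,n).
\]

The half-space polymer with \emph{attraction} $h\in\R$ receives the reward $Y_u+h$ at each time $u$ in a \emph{contact set} $A\subset\lb1,n-1\rb$. It makes excursions between these times. Its free energy is
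\begin{equation}\label{eq:model}
G_n^h=\bigoplus_A\cE(A),\qquad
\cE(A)=\sum_{u\in A}(Y_u+h)+\sum_{a<a'}G^\exc(a,a'),
\end{equation}
where the last sum is over consecutive elements of $A\cup\{0,n\}$. For $\beta<\infty$ this is the usual wetting model with reference measure $dx+\delta_0$, and the \emph{polymer measure} $\Q_n^h$ is the associated Gibbs law of $(A,\pi)$. For $\beta=\infty$, we let $A$ be uniform among the maximizers of $\cE$, and join the contacts by measurably chosen maximizing paths.

\subsection{Main results}
We will see that the limits
\[
g=\lim_{n\to\infty}\frac{\E G_n}n=\lim_{n\to\infty}\frac{\E G_n^\exc}n,
\qquad g(h)=\lim_{n\to\infty}\frac{\E G_n^h}n
\]
exist, and that $g(h)\ge g$. Define
\[
h_c=\sup\{h:g(h)=g\},\qquad
N_n(h)=\E\,\Q_n^h\big[|A|\big],\qquad
\sigma_n=\sqrt{\Var(G_n)}.
\]
LLN separation is thus the condition $h>h_c$. In Section~\ref{sec:bulk} we show that $n^{1/5}\ls\sigma_n\ls n^{1/2}$ for large $n$. Below, $c,C>0$ depend only on $\beta,\rho,\varphi$ and the law of $Y_0$.

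\begin{theorem}[The whole subcritical phase is unbound]\label{thm:sub}
The critical point $h_c$ is finite. For every $h<h_c$ the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The wall has a bounded effect:
\[
\sup_n\E\big[G_n^h-G_n^\exc\big]+\sup_nN_n(h)\le C+C(h_c-h)^{-C}.
\]
\item Contacts occur only near the endpoints: there is $C_h$ such that for all $n,k\ge1$,
\[
\E\,\Q_n^h\big(A\cap[k,n-k]\ne\varnothing\big)\le C_hk^{-c}.
\]
\item The midpoint is at distance of order $\sqrt{n\sigma_n}\gs n^{3/5}$ from the wall:
\[
\lim_{L\to\infty}\limsup_{n\to\infty}\E\,\Q_n^h
\Big(\frac{\pi_{\lfloor n/2\rfloor}}{\sqrt{n\sigma_n}}\notin[L^{-1},L]\Big)=0.
\]
\end{enumerate}
\end{theorem}

This behavior stops exactly at $h_c$.

\begin{theorem}[Critical and near-critical behavior]\label{thm:crit}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item For all large $n$,
\[
c\sigma_n\le\E\big[G_n^{h_c}-G_n^\exc\big]\le C\sigma_n
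\qquad\text{and}\qquad N_n(h_c)\ge c\sigma_n^{1+c}.
\]
\item For $0<h-h_c\le1$,
\[
g(h)-g\ge c(h-h_c)^C\qquad\text{and}\qquad
\liminf_{n\to\infty}\frac{N_n(h)}n\ge c(h-h_c)^C.
\]
\end{enumerate}
\end{theorem}

\begin{remark}[Consequences]
The expected number of contacts is bounded if and only if $h<h_c$. Since $G_n^h\ge G_n^\exc$, Theorem~\ref{thm:sub}(i) also shows that the subsequential limit laws of $(G_n^h-gn)/\sigma_n$ depend neither on $h<h_c$ nor on the law of the wall weights. This is the counterpart of the persistence of GSE fluctuations up to the Baik--Rains point. Theorem~\ref{thm:crit}(ii) excludes a transition of infinite order, such as the one in the slow bond problem \cite{SSZ24}.
\end{remark}

\begin{remark}[Scope]
We use the exact shear invariance of Gaussian steps throughout. Our theorems therefore do not cover the nearest-neighbor lattice model of \cite{Gin23}, where this invariance would have to be replaced by curvature estimates. We make no claim that our exponents are optimal. In particular, we do not prove the predicted law $g(h)-g\asymp(h-h_c)^2$.
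\end{remark}

\subsection{Idea of proof}
Let $\Phi_n(h)$ be the expected gain in free energy due to the wall, at length $n$. It is convex in $h$, and superadditivity will give $\Phi_n(h_c)\ls\sigma_n$. The main step is a finite-size criterion. Roughly, \emph{if $\Phi_T(h)\le y_0\sigma_T$ at one length $T$, for a small constant $y_0$, then $\Phi_n(h)\ls\sigma_T$ at all lengths $n$.}

Suppose that the criterion holds at $h$. At a length $KT$ it then holds with room to spare, because $\sigma$ has grown and $\Phi$ has not. By convexity we can spend this room to move $h$ a fixed fraction of the way to $h_c$. Iterating, we reach every $h<h_c$. The iteration needs $y_0$ to be independent of $T$, so our estimates must be free of logarithmic losses.

The criterion follows from a repulsion estimate: it typically costs order $\sigma_n$ to make an excursion touch the wall in its middle third. To prove this, we move the wall outward by a distance $r$ and evaluate the gain in two ways. Shear invariance bounds the expected gain by $O(r\sqrt{\sigma_n/n})$. On the other hand, a nearly optimal path that touches the wall can enter the new strip. The environment there is independent, and with positive probability it offers a gain as large as the fluctuations at transversal scale $r$. That gain is much larger than the first bound, so such paths are rare. The comparison is in the spirit of essential enhancements \cite{AG91}.

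For this we need bulk estimates that hold up to constants at every scale. Estimates of this kind were obtained for rotationally invariant first passage percolation by Basu--Sidoravicius--Sly \cite{BSS23}; see also Armstrong--Bou-Rabee \cite{AB26}. We borrow from \cite{BSS23} the use of record scales and of a coarse-grained Newman--Piza bound \cite{NP95}. We give a self-contained proof, in which the scale is defined by the moment Lyapunov exponent. Its main tool is a semiconvex variant of an inequality of Chen \cite{Che23}, who in turn builds on \cite{PV18}.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects the basic tools, and Section~\ref{sec:bulk} contains the bulk estimates. In Section~\ref{sec:repel} we prove the repulsion estimate. In Section~\ref{sec:sharp} we prove the finite-size criterion and both theorems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
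The constants $c,C$ may change from line to line, and $\ls,\gs,\asymp$ have their usual meanings. For $p=(x,s)$ and $q=(y,t)$, let $\K(p;q)=(y-x)^2/(2(t-s))$. Set
\[
\kappa=\|\varphi''\|_\infty,\qquad\theta_*=\min\{1,\beta,1/\kappa\},\qquad
\bar\om_u(z)=\frac12\int_{z-1}^{z+1}\om_u(x)\,dx.
\]
The rows are continuous, and $\sup_{[0,1]}|\om_t|$ has Gaussian tails. Their restrictions to sets at mutual distance at least $1$ are independent. The free energy $G_I(x,s;y,t)$ depends only on the rows strictly between $s$ and $t$.

\subsection{Shearing and gluing}
Translating each row by a deterministic amount preserves the law of $\om$. Subtracting from a path the straight line from $p$ to $q$, we obtain
\begin{equation}\label{eq:shear}
G(p;q)+\K(p;q)\overset d=G_{t-s},\qquad
G_+(p;q)+\K(p;q)\succeq G_+(1,0;1,t-s)\quad\text{if }x,y\ge1.
\end{equation}
Here $\succeq$ is stochastic domination. For the second statement, keep only the paths that go at most distance $1$ to the left of the line.

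\begin{lemma}[Gluing]\label{lem:glue}
If $s<u<t$ and $[z-1,z+1]\subset I$, then
\[
G_I(p;q)\ge G_I(p;z,u)+G_I(z,u;q)+\bar\om_u(z)-1.
\]
The same holds when the allowed interval depends on time, provided it contains $[z-1,z+1]$ at time $u$.
\end{lemma}
\begin{proof}
Let $f(z)=G_I(p;z,u)+G_I(z,u;q)$. The operation $\bigoplus$ preserves convexity, so $f(z)+z^2$ is convex. Hence the average of $f$ over $[z-1,z+1]$ is at least $f(z)-1$. By Jensen's inequality, $G_I(p;q)$ is at least the average of $f+\om_u$ over this interval.
\end{proof}

If $(I_j)$ is a partition of $\R$ into intervals of length $r$ and $0<\theta\le\theta_*$, then
\begin{equation}\label{eq:frac}
\exp\Big(\theta\bigoplus_xf(x)\Big)\le r^{\theta/\beta}\sum_j\exp\Big(\theta\sup_{I_j}f\Big),
\end{equation}
because $\theta/\beta\le1$. Applying this with $r=1$ in every row gives
\begin{equation}\label{eq:annealed}
\E e^{\theta_*G_n}\le\Big(C\,\E\exp\big(\theta_*\sup_{[0,1]}\om_0\big)\Big)^n.
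\end{equation}
Here $C$ depends only on $\beta,\theta_*$, and the bound holds for any environment with i.i.d.\ stationary rows of nonnegative mean.

By Lemma~\ref{lem:glue}, $\E G_n-1$ is superadditive. So $g=\lim\E G_n/n$ exists and is finite. We denote centered free energies by a bar:
\[
\oG_I(x,s;y,t)=G_I(x,s;y,t)-g(t-s),\qquad d_n=-\E\oG_n\ge-1.
\]
The sequence $\log\E e^{\theta(\oG_n-1)}$ is superadditive as well. Therefore, for $\theta\in[0,\theta_*]$,
\begin{equation}\label{eq:lyap}
\Lambda(\theta)=\lim_{n\to\infty}\frac1n\log\E e^{\theta\oG_n}
\quad\text{exists, and}\quad
\E e^{\theta\oG_n}\le e^{\theta+n\Lambda(\theta)}.
\end{equation}
The function $\Lambda$ is finite, convex, lower semicontinuous and nonnegative, with $\Lambda(0)=0$. It is therefore continuous and nondecreasing.

\subsection{Comparison of exponential moments}
In this subsection $F$ is any one of the variables $\oG_I(p;q)$. For convex $\varphi$ the next lemma follows from \cite[Theorem~1]{Che23}.

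\begin{lemma}\label{lem:amplify}
Let $\psi(\theta)=\log\E e^{\theta(F-\E F)}$. If $0<\theta'\le\theta_*$ and $|\theta|\le\theta'/3$, then
\[
\psi(\theta)\le3(\theta/\theta')^2\psi(\theta').
\]
\end{lemma}
\begin{proof}
View $F$ as a function of $\mathsf N$. For a direction $v=(v_t)$, let $|v|^2=\sum_t\|v_t\|_{L^2}^2$. We have $|\rho*v_t|\le\|v_t\|_{L^2}$ pointwise. Consequently $F$ is Lipschitz, and
\[
a\mapsto F(\mathsf N+av)+\tfrac12\kappa a^2|v|^2
\]
is convex, since this is true for the energy of each path. Both properties survive conditioning on finitely many coordinates of $\mathsf N$. By martingale convergence we may therefore assume that $F$ is a function on a finite-dimensional Gaussian space.

The Bou\'e--Dupuis formula \cite{BD98,Leh13} states that
\[
\psi(\theta)=\sup_v\E\Big[\theta\big(F(B_1+V)-F(B_1)\big)-\frac12\int_0^1|v(\tau)|^2d\tau\Big],
\qquad V=\int_0^1v(\tau)\,d\tau.
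\]
Here $B$ is a Brownian motion and $v$ ranges over adapted square-integrable drifts. For $\theta\ne0$ put $a=\theta'/(3\theta)$, so that $|a|\ge1$. The convexity above gives
\[
F(B_1+aV)-F(B_1)\ge a\big(F(B_1+V)-F(B_1)\big)-\kappa a^2|V|^2.
\]
Use the drift $av$ in the formula for $\psi(\theta')$. Since $\theta'a=3a^2\theta$ and $\kappa\theta'\le1$, we obtain $\psi(\theta')\ge3a^2\psi(\theta)$.
\end{proof}

\begin{lemma}[The upper tail controls the lower tail]\label{lem:lower}
Let $S\ge1/\theta_*$. If $\E e^{F/S}\le e^2$ and $\E e^{F/(6S)}\ge e^{-a}$, then
\[
\E F\ge-(12a+2)S\qquad\text{and}\qquad\E e^{-F/(6S)}\le e^{3a+1}.
\]
\end{lemma}
\begin{proof}
Let $d=-\E F/S$. By Lemma~\ref{lem:amplify}, $\psi(\pm\frac1{6S})\le\frac1{12}\psi(\frac1S)\le\frac{2+d}{12}$. Also $\psi(\frac1{6S})\ge-a+\frac d6$. Hence $d\le12a+2$, and $\log\E e^{-F/(6S)}\le\frac d6+\frac{2+d}{12}\le3a+1$.
\end{proof}

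\section{Bulk fluctuations have a single regular scale}\label{sec:bulk}

Fix $\eta=1/10$ and define
\[
\theta_n=\max\{\theta\in[0,\theta_*]:\Lambda(\theta)\le1/n\},\quad
U_n=\frac1{\theta_n},\quad
S_n=\max_{1\le\ell\le n}\Big(\frac n\ell\Big)^\eta U_\ell,\quad
w_n=\sqrt{nS_n}.
\]
The sequence $U_n\ge1$ is nondecreasing. Lemma~\ref{lem:amplify} gives $\Lambda(\theta)\le3(\theta/\theta')^2\Lambda(\theta')$ for $0<\theta\le\theta'/3$. Therefore $U_N\le3\sqrt{N/n}\,U_n$ for $N\ge n$, and
\begin{equation}\label{eq:growth}
(N/n)^\eta\le S_N/S_n\le3(N/n)^{1/2}\qquad\text{for }N\ge n.
\end{equation}
In particular $\log n\ls S_n\ls\sqrt n$. We use these bounds without further comment.

We first show that fluctuations are at most of order $S_n$. We then show that they are of this order at every scale.

\subsection{Fluctuations are at most of order $S_n$}

\begin{lemma}[Finite-length approximation of $\Lambda$]\label{lem:transfer}
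For $0<\theta\le\theta_*$ and $N\ge3\ell\ge3$,
\[
\log\E e^{\theta\oG_N}\ge(N-2\ell)\Lambda(\theta)-2\theta d_\ell-\tfrac12\log(N/\ell)-C(1+\theta\log\ell).
\]
\end{lemma}
\begin{proof}
Let $n=N-2\ell$, $r=\sqrt{\ell/\theta}\ge1$ and $I_j=[jr,(j+1)r]$. Let $T_j$ be the maximum of $\oG(x,0;y,n)$ over $x\in I_0$ and $y\in I_j$. Decompose $\oG_{kn}$ at the multiples of $n$, apply \eqref{eq:frac} at each of them, and let $k\to\infty$. Since $\E\exp(\theta\sup_{I_0}\om_0)\le(Cr)^\theta$, we get
\[
e^{n\Lambda(\theta)}\le(Cr)^{C\theta}\sum_j\E e^{\theta T_j}.
\]
Let $(x,y)$ attain $T_j$, and glue along $(0,-\ell)$, $(x,0)$, $(y,n)$, $(jr,n+\ell)$. The new pieces use rows that are independent of $(T_j,x,y)$. By \eqref{eq:shear} and the conditional Jensen inequality,
\[
\E e^{\theta T_j}\le e^{2\theta d_\ell+3}\,\E e^{\theta\oG(0,-\ell;jr,n+\ell)}
=e^{2\theta d_\ell+3}e^{-j^2\ell/(2N)}\,\E e^{\theta\oG_N}.
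\]
Sum over $j$, and note that $\theta\log(Cr)\ls1+\theta\log\ell$.
\end{proof}

\begin{lemma}[One-point tails]\label{lem:onepoint}
We have $\E e^{\oG_n/S_n}\le e^2$ and $\E e^{-\oG_n/(6S_n)}\le C$. In particular $d_n\ls S_n$ and $\sigma_n\ls S_n$.
\end{lemma}
\begin{proof}
The first bound is \eqref{eq:lyap}. Fix an integer $K$ with $K^\eta\ge8$, and for $n\ge K$ let $\ell=\lfloor n/K\rfloor$. Apply Lemma~\ref{lem:transfer} with $\theta=1/(6S_n)$, and then Lemma~\ref{lem:lower}. This gives $d_n\le4d_\ell+CS_n$. Since $4S_\ell\le S_n/2$, induction yields $d_n\ls S_n$. By Jensen's inequality, Lemma~\ref{lem:lower} now applies with $a=O(1)$.
\end{proof}

We next make these bounds uniform in the endpoints. A \emph{window} is a time interval with integer endpoints.

\begin{lemma}[Uniform estimate]\label{lem:uniform}
Let $I$ be $\R$ or $\R_+$, and let $\Delta$ be a window of length $n$. There is a random variable $\xi=\xi_I(\Delta)\ge1$, determined by $(\om_t(x):t\in\Delta,\,x\in I)$, such that $\P(\xi>a)\le Ce^{-ca}$ and the following holds. For all $s,t\in\Delta$ and $x,y\in I$, set
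\[
\mathsf e=S_n\Big(\xi+C\log\Big(2+\frac{|x|+|y|}{w_n}\Big)\Big).
\]
Then $|\om_s(x)|\le\mathsf e$, and
\[
(\oG_I+\K)(x,s;y,t)\ge-\mathsf e\ \text{ if }t>s,\qquad
(\oG_I+\K)(x,s;y,t)\le\mathsf e\ \text{ if }t-s\ge n/10.
\]
\end{lemma}

The proof for $I=\R_+$ needs the one-point bound of Lemma~\ref{lem:half} below. That lemma uses only the case $I=\R$.

\begin{proof}
Take $\Delta=[0,n]$. It suffices to find some $\xi$ with the stated tail, since the smallest admissible $\xi$ has the stated measurability. The bound on $\om$ is a union bound over rows and unit intervals.

\emph{Lower bound.} Let $r_j$ be the power of two in $[w_{2^j},2w_{2^j})$, and let $r_{-1}=r_0$. A \emph{link of level $j$} is a pair $(z,u),(z',u')$ such that $[u,u']\subset[0,n]$ is a dyadic interval of length $2^j$ and $z,z'\in r_{j-1}\Z$. If $I=\R_+$, we also require $z,z'\ge1$. Its \emph{cost} is
\[
-(\oG_I+\K)(z,u;z',u')-\bar\om_{u'}(z').
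\]
By \eqref{eq:shear} and the one-point bound, the cost has an exponential upper tail on the scale $S_{2^j}$. For $R\ge1$ there are $O(R^2(n/2^j)^3)$ links of level $j$ with $|z|+|z'|\le Rw_n$. A union bound over $j$ and dyadic $R$ gives a variable $\xi'\ge1$ with exponential tail such that every link has cost at most
\begin{equation}\label{eq:link}
CS_{2^j}\Big(\xi'+\log\frac n{2^j}+\log\Big(2+\frac{|z|+|z'|}{w_n}\Big)\Big).
\end{equation}

Partition $[s,t]$ into the maximal dyadic subintervals that either have length $1$ or have length at most their distance to $\{s,t\}$. Each level occurs a bounded number of times, and adjacent levels differ by at most one. The first and last intervals have length $1$.

Let $\gamma$ be the straight line from $(x,s)$ to $(y,t)$. At each interior division time $u$, choose a point of $r_j\Z$ in $[\gamma(u)+1,\gamma(u)+1+r_j]$, where $j$ is the smaller adjacent level. All resulting pieces are links, except for the first and last, on which $\oG_I+\K=-g$. The sum of $\K$ over the pieces exceeds $\K(x,s;y,t)$ by the kinetic energy of the deviation from $\gamma$. This excess is at most $C\sum_jw_{2^j}^2/2^j\ls S_n$. Glue the pieces and sum \eqref{eq:link}. The lower bound follows, because $\sum_{2^j\le n}S_{2^j}(1+\log(n/2^j))\ls S_n$.

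\emph{Upper bound.} It is enough to treat $I=\R$. Extend $\gamma$ linearly, and choose $z,z'\in w_n\Z$ within $w_n$ of $\gamma(-n),\gamma(2n)$. Since $t-s\ge n/10$, we have $|z|+|z'|\ls|x|+|y|+w_n$. Glue along $(z,-n)$, $(x,s)$, $(y,t)$, $(z',2n)$, and use the bounds already proved, on the window $[-n,2n]$. This gives
\[
(\oG+\K)(x,s;y,t)\le(\oG+\K)(z,-n;z',2n)+O(\mathsf e).
\]
Lemma~\ref{lem:onepoint} and a union bound over $z,z'$ control the right side.
\end{proof}

Let $\oG_n^{\out,L}$ be the restriction of $\oG_n$ to paths that leave $[-Lw_n,Lw_n]$.

\begin{lemma}[Confinement]\label{lem:confine}
For $L\ge1$ we have $\oG_n^{\out,L}\le(C\xi-L^2/8)S_n$, where $\xi=\xi_\R([-n,2n])$.
\end{lemma}
\begin{proof}
For $0<u<n$, gluing gives
\[
\oG(0,0;z,u)\le\oG(0,-n;z,u)-\oG(0,-n;0,0)-\bar\om_0(0)+1.
\]
There is a symmetric bound on $\oG(z,u;0,n)$. Lemma~\ref{lem:uniform} then yields
\begin{align*}
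\oG(0,0;z,u)+\om_u(z)+\oG(z,u;0,n)
&\le-\frac{z^2}{2n}+CS_n\Big(\xi+\log\Big(2+\frac{|z|}{w_n}\Big)\Big)\\
&\le-\frac{z^2}{4n}+C\xi S_n.
\end{align*}
Apply $\bigoplus$ over $u$ and $|z|>Lw_n$.
\end{proof}

\begin{lemma}[One-point tails in the half-space]\label{lem:half}
We have $\E\exp\big(-\oG_+(1,0;1,n)/(6S_n)\big)\le C$.
\end{lemma}
\begin{proof}
Let $r=Lw_n$, with $L$ a large constant. For $m\le n$, Lemmas~\ref{lem:onepoint} and~\ref{lem:confine} show that $\oG_+(r,0;r,m)\ge-CS_n$ with probability at least $1/2$. Since $G_+\le G$, Lemma~\ref{lem:lower} gives $\E\oG_+(r,0;r,m)\ge-CS_n$.

Let $d_n^+=-\E\oG_+(1,0;1,n)$, and take $\ell=\lfloor n/K\rfloor$ as in Lemma~\ref{lem:onepoint}. Glue along $(1,0)$, $(r,\ell)$, $(r,n-\ell)$, $(1,n)$. By \eqref{eq:shear},
\[
d_n^+\le2d_\ell^++r^2/\ell+CS_n\le2d_\ell^++CS_n.
\]
Induction gives $d_n^+\ls S_n$, and we apply Lemma~\ref{lem:lower} again.
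\end{proof}

Lemma~\ref{lem:uniform} is now proved in both cases. In particular,
\begin{equation}\label{eq:excmean}
gn-CS_n\le\E G_n^\exc\le gn+1.
\end{equation}

\subsection{Fluctuations are at least of order $S_n$}
We begin with the classical argument behind the exponents $1/5$ and $3/5$; compare \cite{NP95,Pet00}.

\begin{lemma}\label{lem:fifth}
We have $S_n\gs n^{1/5}$.
\end{lemma}
\begin{proof}
Let $n$ be large, and let $\Q$ be the Gibbs measure of $G_n$, or a maximizing path if $\beta=\infty$. Let $X_B$ be the number of times $u$ with $|\zeta_u(\pi_u)|>B$. Add $a\mathbf1\{|\zeta|>B\}$ to the environment. If $B$ is large depending on $a$, then by \eqref{eq:annealed} the expected free energy remains at most $Cn$, with $C$ independent of $a$. By Jensen's inequality it has increased by at least $a\E\Q[X_B]$. We can therefore fix $B$ with $\E\Q[X_B]\le n/4$. By Lemmas~\ref{lem:onepoint} and~\ref{lem:confine}, we can also fix $L$ with $\E\Q(\max_u|\pi_u|>Lw_n)\le1/4$.

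Let $v_u$ be the indicator of $[-Lw_n-1,Lw_n+1]$ for $0<u<n$, and let $v_u=0$ otherwise. Then $|v|^2\asymp nw_n$. Shift $\mathsf N$ by $v/|v|$. Since $\varphi'$ is bounded below on compact sets, Jensen's inequality shows that $\E G_n$ increases by at least $cn/|v|$. By the Cameron--Martin formula and Cauchy--Schwarz, it increases by at most $\sqrt{e-1}\,\sigma_n\ls S_n$. Hence $n\ls S_n^2w_n=S_n^{5/2}n^{1/2}$.
\end{proof}

Call $n$ a \emph{record} if $S_n=U_n$. Since $S_n/n^\eta=\max_{\ell\le n}U_\ell/\ell^\eta$ and $\eta<1/5$, there are infinitely many records.

\begin{lemma}[Favorable tubes]\label{lem:tube}
For all $D,M\ge1$ there are a power of two $k$ and a constant $p>0$ with the following property. If $n$ is large, $S_n\le DU_n$ and $\ell=kn$, then
\[
\P\big(\oG_{[-w_\ell,w_\ell]}(0,0;0,\ell)\ge MS_\ell\big)\ge p.
\]
\end{lemma}
\begin{proof}
Let $\theta=\theta_n$. For large $n$ we have $\theta<\theta_*$, so $\Lambda(\theta)=1/n$. If $K^\eta\ge2D$, then $U_{\lfloor n/K\rfloor}\le K^{-\eta}S_n\le U_n/2$. Hence $\Lambda(2\theta)\le2K/n$. For $N=k_0n$, Lemma~\ref{lem:transfer} with $\ell=n$ and \eqref{eq:lyap} give
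\[
\log\E e^{\theta\oG_N}\ge k_0-\tfrac12\log k_0-CD,\qquad
\log\E e^{2\theta\oG_N}\le1+2Kk_0.
\]
Fix a power of two $k_0$ for which the first bound is at least $4D+1$. By the Paley--Zygmund inequality, $\oG_N\ge4DU_n\ge4S_n$ with probability at least some $p_0=p_0(D)>0$. By Lemma~\ref{lem:confine} there is $L_0=L_0(D)$ such that
\[
\P\big(\oG_{[-L_0w_N,L_0w_N]}(0,0;0,N)\ge3S_n\big)\ge p_0/2.
\]
Glue $k_1$ consecutive independent copies, and require $\bar\om-1\ge-S_n$ at each junction. With probability at least $(p_0/4)^{k_1}$, the free energy of this tube over the length $\ell=k_0k_1n$ is at least $2k_1S_n$. Finally, $S_\ell\le3\sqrt{k_0k_1}\,S_n$ and $w_\ell\ge\sqrt{k_1}\,w_N$. So any sufficiently large power of two $k_1$ will do.
\end{proof}

\begin{theorem}[All scales are regular]\label{thm:regular}
For large $n$ we have $U_n\asymp S_n\asymp\sigma_n$. Moreover, for every $M$ there is $p>0$ such that for all large powers of two $\ell$,
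\begin{equation}\label{eq:tube}
\P\big(\oG_{[-w_\ell,w_\ell]}(0,0;0,\ell)\ge MS_\ell\big)\ge p.
\end{equation}
\end{theorem}
\begin{proof}
We show that consecutive large records have bounded ratio. Let $n$ be a large record. Let $\ell=kn$ be given by Lemma~\ref{lem:tube}, with $D=1$ and a constant $M$ chosen below. Let $K$ be a large integer, and assume that $n$ is large in terms of $K$. The constants $C_1,\dots,C_4$ below depend on neither $M$ nor $K$.

Since $|d_m|\ls S_m$, averaging over increments gives a multiple $N$ of $3\ell$ in $(3K\ell,6K\ell]$ with
\begin{equation}\label{eq:increment}
\E\oG_N-\E\oG_{N-3\ell}\le CS_\ell.
\end{equation}
Consider the slabs $[s,t]=[s,s+3\ell]\subset[N/4,3N/4]$ with $s\in3\ell\Z$. There are at least $K/3$ of them. For $z\in3w_\ell\Z$, let
\[
\mathsf E_{s,z}=\big\{\oG_{[z-w_\ell,z+w_\ell]}(z,s+\ell;z,s+2\ell)\ge MS_\ell\big\}.
\]
These events are increasing and independent, and each has probability at least $p$.

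Fix a slab, and let $\cF$ be generated by the rows outside $[s,t]$. Put
\[
f(x)=\oG(0,0;x,s)+\oG(x,t;0,N),
\]
and let $X$ be the smallest maximizer of $f(x)+x^2/N^2$. It is $\cF$-measurable. Comparing with $x=0$ in Lemma~\ref{lem:uniform} gives $\E X^2\ls w_N^2$.

The variable $\bigoplus_x[f(x)+\om_s(x)]$ has the law of $\oG_{N-3\ell}$. It is at most
\[
f(X)+X^2/N^2+\bigoplus_x[\om_s(x)-x^2/N^2].
\]
By \eqref{eq:frac}, the last term has mean at most $C\log N$, and $\log N\le S_\ell$ for large $n$. With \eqref{eq:increment}, this gives $\E f(X)\ge\E\oG_N-C_1S_\ell$. In the other direction, gluing at $(X,s)$ and $(X,t)$ gives $\E[\oG_N\mid\cF]\ge f(X)-CS_\ell$. By Markov's inequality, with probability at least $1/2$,
\begin{equation}\label{eq:typical}
\E[\oG_N\mid\cF]\le f(X)+C_2S_\ell\qquad\text{and}\qquad|X|+3w_\ell\le C_3w_N.
\end{equation}

Let $z$ be the point of $3w_\ell\Z$ nearest to $X$. Gluing at $(X,s)$, $(z,s+\ell)$, $(z,s+2\ell)$, $(X,t)$ gives
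\[
\E[\oG_N\mid\cF,\mathsf E_{s,z}]\ge f(X)+(M-C_4)S_\ell.
\]
Choose $M=C_2+C_4+1$. On the event \eqref{eq:typical}, conditioning on $\mathsf E_{s,z}$ then raises $\E[\oG_N\mid\cF]$ by at least $S_\ell$. For every other $z$, this conditioning does not lower it. Indeed, increasing functions of a Gaussian field with nonnegative covariances are positively correlated \cite{Pit82}. Therefore
\[
\sum_{|z|\le C_3w_N}\Cov(\oG_N,\mathbf1_{\mathsf E_{s,z}})\ge pS_\ell/2.
\]
Sum over the slabs, and apply Cauchy--Schwarz and independence:
\[
KS_\ell\ls S_N(Kw_N/w_\ell)^{1/2}\ls K^{3/4}S_N(S_N/S_\ell)^{1/4}.
\]
Thus $S_N\ge cK^{1/5}S_\ell$, with $c$ independent of $K$. For a large fixed $K$ this exceeds $(N/\ell)^\eta S_\ell$. So there is a record in $(\ell,N]$, as claimed.

By \eqref{eq:growth} and the monotonicity of $U$, it follows that $S_n\ls U_n$ for all $n$. Lemma~\ref{lem:tube} now gives \eqref{eq:tube}. Finally, take a power of two $\ell\in[n/4,n/2]$, and glue a favorable tube of length $\ell$ to a typical piece of length $n-\ell$. This shows that $\P(\oG_n\ge2S_n)\ge c$. Since $\E\oG_n\le1$, we conclude that $\sigma_n\gs S_n$.
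\end{proof}

\section{The excursion is repelled from the wall}\label{sec:repel}

The best free energy available to an excursion that approaches the wall in its middle third is measured by
\[
\Theta_{n,\ell}=\max_{u\in\lb n/3,2n/3\rb}\ \max_{0\le z\le w_\ell}
\big[\oG_+(0,0;z,u)+\om_u(z)_++\oG_+(z,u;0,n)\big].
\]

\begin{theorem}[Repulsion]\label{thm:repel}
For all sufficiently large powers of two $\ell_0$ and all $n\ge3$,
\[
\P\big(\Theta_{n,\ell_0}\ge\oG_n^\exc-S_{\ell_0}\big)\le C(\ell_0/n)^{1/8}.
\]
\end{theorem}

We first bound the gain from moving the wall. For $r>0$, let $\lambda=11r/n^2$ and $q_\lambda(u)=\lambda u(n-u)/2$, so that $q_\lambda\ge r$ on $[n/4,3n/4]$. Let $G^\bent_{n,r}$ be the free energy of paths from $(0,0)$ to $(0,n)$ with $\pi_u\ge-q_\lambda(u)$ for all $u$. Clearly $G^\bent_{n,r}\ge G_n^\exc$.

\begin{lemma}[Moving the wall gains little]\label{lem:bend}
If $r\le w_n/11$, then $\E[G^\bent_{n,r}-G_n^\exc]\le CrS_n/w_n$.
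\end{lemma}
\begin{proof}
Let $f_+(\lambda)$ and $f(\lambda)$ be the expectations of $G_n^\exc$ and $G_n$ after $\lambda\sum_u\pi_u$ is added to the energy. Let $k_\lambda\le\lambda^2n^3$ be the kinetic energy of $q_\lambda$. The second difference of $q_\lambda$ is $-\lambda$. So the substitution $\pi\mapsto\pi+q_\lambda$ and summation by parts give
\[
\E G^\bent_{n,r}=f_+(\lambda)-k_\lambda,\qquad \E G_n=f(\lambda)-k_\lambda.
\]
Let $\lambda_0=w_n/n^2\ge\lambda$. The second identity gives $f_+(\lambda_0)\le f(\lambda_0)\le gn+1+S_n$. By \eqref{eq:excmean} and the convexity of $f_+$,
\[
f_+(\lambda)-f_+(0)\le\frac\lambda{\lambda_0}\big(f_+(\lambda_0)-f_+(0)\big)\le\frac{CrS_n}{w_n}.\qedhere
\]
\end{proof}

\begin{lemma}[Favorable detours behind the wall]\label{lem:detour}
There is a constant $L$ with the following property. For every $M$ there is $p>0$ such that for all large powers of two $\ell$,
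\[
\P\big(\oG_{[-Lw_\ell,-1]}(1,0;1,\ell)\ge MS_\ell\big)\ge p.
\]
This event is independent of the environment on $\R_+$.
\end{lemma}
\begin{proof}
With $z=w_\ell+2$, glue along
\[
(1,0),\quad(-2,1),\quad(-z,\ell/4),\quad(-z,3\ell/4),\quad(-2,\ell-1),\quad(1,\ell).
\]
The first and last pieces are deterministic constants. The middle piece is handled by \eqref{eq:tube}. By shearing and reflection, each of the other two pieces stochastically dominates
\[
\oG_{[0,(L-3)w_\ell]}(1,0;1,\ell/4-1)-CS_\ell.
\]
For large $L$, Lemmas~\ref{lem:confine} and~\ref{lem:half} show that this is at least $-CS_\ell$ with probability at least $1/2$. The five pieces and the four junction terms use disjoint sets of rows, so they are independent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:repel}]
We may assume that $n/\ell_0$ is large. Let $m=\lfloor\frac18\log_2(n/\ell_0)\rfloor$ and $\ell_j=2^j\ell_0$.

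\emph{Step 1: every time has a good scale.} For $t\in\ell_0\Z$, set
\[
\xi_0=\xi_{\R_+}([t-\ell_0,t+\ell_0]),\qquad
\xi_j=\xi_{\R_+}([t-\ell_j,t-\ell_{j-1}])+\xi_{\R_+}([t+\ell_{j-1},t+\ell_j])
\]
for $1\le j\le m$. Taking alternate windows splits them into two families of disjoint windows. By Cauchy--Schwarz, $\E\exp(c\sum_j\xi_j)\le C^m$. So there is a constant $M_0$ with $\P(\sum_j\xi_j>M_0m)\le2^{-16m}$.

Let $\mathsf G$ be the event that $\sum_j\xi_j\le M_0m$ for every $t\in\ell_0\Z\cap[0,n]$. Then $\P(\mathsf G^c)\ls\ell_0/n$. Recall that $S_{\ell_j}\le2^{-\eta(i-j)}S_{\ell_i}$ for $j\le i$. Averaging over $i$ shows that, on $\mathsf G$, every such $t$ has an index $i\in\lb2,m\rb$ with
\begin{equation}\label{eq:good}
\sum_{j\le i}\xi_jS_{\ell_j}\le CS_{\ell_i}.
\end{equation}

\emph{Step 2: estimates at a good scale.} Fix $t$ and $i$ satisfying \eqref{eq:good}, and write $\ell=\ell_i$ and $S=S_\ell$. We claim that there is a constant $M\ge1$ such that, for $x,y\ge0$, $|u-t|\le\ell_0/2$ and $0\le z\le w_{\ell_0}$, we have $\om_u(z)\le MS$ and
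\begin{align}
\oG_+(x,t-\ell;1,t-\ell/2)+\bar\om_{t-\ell/2}(1)-1&\ge-2x^2/\ell-MS,\label{eq:access}\\
\oG_+(x,t-\ell;y,t+\ell)&\ge-0.3(x^2+y^2)/\ell-MS,\label{eq:straight}\\
\oG_+(x,t-\ell;z,u)&\le-0.4x^2/\ell+MS.\label{eq:touch}
\end{align}
The reflections of \eqref{eq:access} and \eqref{eq:touch} about time $t$ hold by the same proofs.

The bound on $\om_u(z)$ and \eqref{eq:access} follow directly from Lemma~\ref{lem:uniform}. For \eqref{eq:straight}, glue at the times $t\pm\ell_j$, $j<i$, at the points one unit to the right of the straight line. Apply Lemma~\ref{lem:uniform} in each window. Replacing $w_{\ell_j}$ by $w_\ell$ in a logarithmic term costs $O(i-j+1)$, and $\sum_{j\le i}(i-j+1)S_{\ell_j}\ls S$. By \eqref{eq:good}, the left side of \eqref{eq:straight} is therefore at least
\[
-\frac{(x-y)^2}{4\ell}-CS\log\Big(2+\frac{x+y}{w_\ell}\Big).
\]
This suffices, since $(x-y)^2\le x^2+y^2$ for $x,y\ge0$.

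For \eqref{eq:touch}, decompose according to the positions $z_j$ at the times $t-\ell_j$, where $z_i=x$. Let $\mathsf k$ be the kinetic energy of the broken line through these points and $(z,u)$. By Cauchy--Schwarz, $|z_j-z|^2\le3\ell_j\mathsf k$, and so $z_j/w_{\ell_j}\le1+\sqrt{3\mathsf k/S_{\ell_j}}$. By Lemma~\ref{lem:uniform} and \eqref{eq:good}, the pieces and the weights at their junctions sum to at most
\[
-\mathsf k+CS\log\big(2+\sqrt{\mathsf k/S}\big)\le-0.99\,\mathsf k+CS.
\]
Since $i\ge2$, we have $\mathsf k\ge(x-z)^2/(2.25\ell)$. Hence $0.98\,\mathsf k\ge0.4x^2/\ell-CS$. Applying $\bigoplus$ over $z_0,\dots,z_{i-1}$ to the remaining term $-0.01\,\mathsf k$ contributes at most $C\sum_{j\le i}\log\ell_j\ls S$. This proves \eqref{eq:touch}.

\emph{Step 3: a near-contact gives access to a detour.} Let
\[
\mathsf E=\mathsf G\cap\{\Theta_{n,\ell_0}\ge\oG_n^\exc-S_{\ell_0}\}.
\]
On $\mathsf E$, choose $(u,z)$ attaining $\Theta_{n,\ell_0}$, a time $t\in\ell_0\Z$ nearest to $u$, and a good scale $\ell$ for $t$. We make these choices measurably in the environment on $\R_+$. Note that $[t-\ell,t+\ell]\subset[n/4,3n/4]$. Define the convex function
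\[
\Psi(a)=\bigoplus_{x,y\ge0}\Big[\oG_+(0,0;x,t-\ell)+\om_{t-\ell}(x)-a\frac{x^2+y^2}\ell+\om_{t+\ell}(y)+\oG_+(y,t+\ell;0,n)\Big].
\]
By \eqref{eq:straight} and \eqref{eq:touch} respectively,
\[
\Psi(0.3)\le\oG_n^\exc+MS,\qquad
\Psi(0.4)\ge\Theta_{n,\ell_0}-3MS\ge\oG_n^\exc-4MS.
\]
Convexity gives
\begin{equation}\label{eq:extrapolate}
\Psi(2)\ge17\Psi(0.4)-16\Psi(0.3)\ge\oG_n^\exc-84MS.
\end{equation}
In words, a nearly optimal path cannot approach the wall steeply, since it would then gain by cutting the corner.

Let $r=Lw_{\ell_m}$, which is at most $w_n/11$. Condition on the environment on $\R_+$. By Lemma~\ref{lem:detour}, with conditional probability at least $p$,
\[
\oG_{[-r,-1]}(1,t-\ell/2;1,t+\ell/2)\ge87MS.
\]
In that case, glue at $(1,t\pm\ell/2)$ and use \eqref{eq:access} and \eqref{eq:extrapolate}:
\[
\oG^\bent_{n,r}\ge\Psi(2)-2MS+87MS\ge\oG_n^\exc+S_{\ell_0}.
\]
Thus $pS_{\ell_0}\P(\mathsf E)\le\E[G^\bent_{n,r}-G_n^\exc]$. By Lemma~\ref{lem:bend} and \eqref{eq:growth},
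\[
\P(\mathsf E)\ls\frac{w_{\ell_m}S_n}{w_nS_{\ell_0}}
\ls2^m\Big(\frac{\ell_0S_n}{nS_{\ell_0}}\Big)^{1/2}
\ls2^m\Big(\frac{\ell_0}n\Big)^{1/4}\le\Big(\frac{\ell_0}n\Big)^{1/8}.\qedhere
\]
\end{proof}

The cost of forcing a contact in the middle third is
\[
\Gamma_n=\min_{u\in\lb n/3,2n/3\rb}\big[G^\exc(0,n)-G^\exc(0,u)-G^\exc(u,n)\big].
\]
Given $x\ge1$, apply Theorem~\ref{thm:repel} with the smallest admissible $\ell_0$ such that $S_{\ell_0}\ge x$. Then $S_{\ell_0}\ls x$. If $\ell_0\le n$, then $\ell_0/n\le9(S_{\ell_0}/S_n)^2$, and otherwise $x\gs S_n$. In both cases,
\begin{equation}\label{eq:gap}
\P(\Gamma_n\le x)\le C(x/S_n)^{1/4}\qquad\text{for all }x\ge1.
\end{equation}

\section{The transition is sharp}\label{sec:sharp}

\subsection{Polymer ordering and the gain from the wall}
A \emph{block} is a finite set of consecutive integers. From now on $I$ and $J$ denote sets of times. For a block $I=\lb a+1,b-1\rb$ and $A\subset I$, define $\cE_I(A)$ as in \eqref{eq:model}, with endpoints $a,b$. Let $\Q_I$ be the corresponding law of $A$. For $J\subset I$, define
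\[
R(J;I)=\bigoplus_{A\subset I}\cE_I(A)-\bigoplus_{A\subset I\setminus J}\cE_I(A),\qquad W(I)=R(I;I).
\]
Thus $R(J;I)$ is the gain from allowing contacts in $J$, and $0\le R(J;I)\le W(I)$. The variables $W(I)$ are independent for disjoint blocks.

\begin{lemma}[Ordering]\label{lem:order}
Let $I'\subset I$ be blocks, and let $J,J'\subset I$. Then $R(J\cup J';I)\le R(J;I)+R(J';I)$. If $J\subset I'$, then
\[
R(J;I)\le R(J;I')\qquad\text{and}\qquad
\Q_I(A\cap J\ne\varnothing)\le\Q_{I'}(A\cap J\ne\varnothing).
\]
In particular, $W$ is subadditive under partitions into blocks.
\end{lemma}
\begin{proof}
The energy of a path is a supermodular function of its coordinates. Applying $\bigoplus$ over some of the coordinates preserves supermodularity. For $\beta<\infty$ this is the closure of multivariate total positivity under marginals \cite{KR80}. For $\beta=\infty$ it follows by taking the pointwise maximum and minimum of two paths. Hence, for $b<c$ and $x,y\ge0$,
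\[
G_+(x,b;y,c)+G_+(0,b;0,c)\ge G_+(x,b;0,c)+G_+(0,b;y,c).
\]
For $a<b<c<d$, add $G_+(0,a;x,b)+\om_b(x)+\om_c(y)+G_+(y,c;0,d)$ to both sides and apply $\bigoplus_{x,y\ge0}$. This gives
\[
G^\exc(a,d)+G^\exc(b,c)\ge G^\exc(a,c)+G^\exc(b,d).
\]
Therefore the increment of $\cE_I$ from adding a contact increases when the gap containing it shrinks. That is, $\cE_I$ is supermodular.

For $\beta<\infty$, the FKG inequality \cite{FKG71} now says that increasing events are positively correlated under $\Q_I$. Since $R(J;I)=-\beta^{-1}\log\Q_I(A\cap J=\varnothing)$, the first claim follows. For the others, condition on the increasing event that the neighbors of $I'$ in $I$ belong to $A$. The conditional law of $A\cap I'$ is $\Q_{I'}$. For $\beta=\infty$, apply this argument to the weights $e^{\beta'\cE_I(A)}$ and let $\beta'\to\infty$.
\end{proof}

Define
\[
\Phi_n(h)=\E W(\lb1,n\rb)=\E\big[G^h_{n+1}-G^\exc_{n+1}\big].
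\]
The variable $W(\{1\})\le\beta^{-1}\log2+(Y_1+h-G_2^\exc)_+$ has all moments. So $\Phi_n$ is finite, convex and nondecreasing in $h$, and it tends to $0$ as $h\to-\infty$.

The sequence $\E G_n^h+\E Y_0+h$ is superadditive, and it is at most $C_hn$ by Lemma~\ref{lem:order}. Hence $g(h)$ exists and is finite, and
\begin{equation}\label{eq:fekete}
\E G_n^h\le g(h)n-\E Y_0-h.
\end{equation}
The function $g(\cdot)$ is convex, hence continuous. By \eqref{eq:excmean}, $g(h)-g=\lim\Phi_n(h)/n\ge0$. Taking $A=\lb1,n-1\rb$ gives $g(h)\ge\E Y_0+h$, so $h_c\le g-\E Y_0$.

In the rest of the paper we consider only $h\le g-\E Y_0+2$, and constants are uniform over this range. Fix $\delta=1/1000$, and set
\[
b_n=b_n(h)=\max_{1\le\ell\le n}(n/\ell)^\delta\big(1+\Phi_\ell(h)\big).
\]

\begin{lemma}[The mean controls higher moments]\label{lem:moments}
Let $W_n^*$ be the maximum of $W(I)$ over blocks $I\subset\lb1,n\rb$, and let $p=2/\delta$. Then $\|W_n^*\|_{L^p}\ls b_n$.
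\end{lemma}
\begin{proof}
Let $x_n=\|W(\lb1,n\rb)\|_{L^p}$. Rosenthal's inequality \cite{Ros70} for independent $X_i\ge0$ states that
\[
\Big\|\sum_iX_i\Big\|_{L^p}\le C_p\Big(\sum_i\E X_i+\Big(\sum_i\E X_i^p\Big)^{1/p}\Big).
\]
By subadditivity, $x_{mn}\le C_p(m\Phi_n+m^{1/p}x_n)$. Fix a power of two $m$ with $C_pm^{1/p}\le m^\delta/2$. Then $x_{mn}/b_{mn}\le C_pm+x_n/(2b_n)$. By induction, $x_{2^j}\ls b_{2^j}$ for all $j$.

Every block is a disjoint union of dyadic blocks $\lb k2^j+1,(k+1)2^j\rb$, with at most two of each length. Therefore
\[
\|W_n^*\|_{L^p}\le2\sum_{2^j\le n}(n/2^j)^{1/p}x_{2^j}
\ls b_n\sum_{2^j\le n}(2^j/n)^{\delta/2}\ls b_n.\qedhere
\]
\end{proof}

For a block $J$ and odd $k$, let $kJ$ be the concentric block with $k|J|$ elements.

\begin{lemma}[Contacts in a middle block are rare]\label{lem:middle}
If $\ell=3|J|$, then
\[
\E\,\Q_{3J}(A\cap J\ne\varnothing)\ls(b_\ell/S_\ell)^{1/5},\qquad
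\E R(J;3J)\ls b_\ell(b_\ell/S_\ell)^{1/10}.
\]
\end{lemma}
\begin{proof}
Take $3J=\lb1,\ell\rb$ and $n=\ell+1$, so that $J\subset[n/3,2n/3]$. Let
\[
Z=2W_\ell^*+\max_{u\le\ell}(Y_u+h)_++3\beta^{-1}\log n.
\]
By Lemma~\ref{lem:moments} and the bound $b_\ell\ge\ell^\delta$, we have $\E Z\ls b_\ell$. Splitting at a contact $u\in J$ gives
\[
\bigoplus_{A\cap J\ne\varnothing}\cE_{3J}(A)\le\cE_{3J}(\varnothing)-\Gamma_n+Z-2\beta^{-1}\log n.
\]
On $\{\Gamma_n>Z\}$, both $\Q_{3J}(A\cap J\ne\varnothing)$ and $R(J;3J)$ are therefore at most $Cn^{-2}$. By \eqref{eq:gap} and Markov's inequality, with $x=b_\ell^{4/5}S_\ell^{1/5}$,
\[
\P(\Gamma_n\le Z)\ls(x/S_\ell)^{1/4}+b_\ell/x\ls(b_\ell/S_\ell)^{1/5}.
\]
This proves the first bound. For the second, use $R(J;3J)\le W_\ell^*$ and Cauchy--Schwarz on $\{\Gamma_n\le Z\}$.
\end{proof}

\subsection{A finite-size criterion}
We use the following covering of $\lb1,n\rb$. Given a power of two $T$, let $\mathcal J(n,T)$ be the family of maximal dyadic blocks $J$ such that $|J|\ge T$ and $5J\subset\lb1,n\rb$. These blocks are disjoint. They cover all sites except the first $2T$ and fewer than $3T$ of the last ones. By maximality, each lies within $O(|J|)$ of an end of $\lb1,n\rb$. So each length occurs a bounded number of times.

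\begin{lemma}[Finite-size criterion]\label{lem:criterion}
There is $y_0>0$ with the following property. If $T$ is a power of two and $b_T(h)\le y_0S_T$, then
\[
\Phi_n(h)\le10y_0S_T\quad\text{for all }n,\qquad
b_n(h)\le11y_0S_T(n/T)^\delta\quad\text{for all }n\ge T.
\]
In particular $g(h)=g$.
\end{lemma}
\begin{proof}
Let $B=y_0S_T\ge b_T\ge1$. Then $\Phi_\ell\le B$ for $\ell\le T$. By subadditivity, $\Phi_n\le10B$ for $n\le10T$. Now let $n>10T$, and suppose that $\Phi_\ell\le10B$ for all $\ell<n$. For $T\le\ell<n$, it follows that
\[
b_\ell\le11B(\ell/T)^\delta\qquad\text{and}\qquad b_\ell/S_\ell\le11y_0(\ell/T)^{\delta-\eta}.
\]
The two uncovered end blocks contribute at most $6B$ to $\Phi_n$. By Lemmas~\ref{lem:order} and~\ref{lem:middle},
\[
\Phi_n\le6B+\sum_{J\in\mathcal J(n,T)}\E R(J;3J)
\le6B+CBy_0^{1/10}\sum_{j\ge0}2^{j(\delta+(\delta-\eta)/10)}.
\]
The exponent $\delta+(\delta-\eta)/10$ is negative. So the right side is at most $10B$ if $y_0$ is small, which closes the induction.
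\end{proof}

\subsection{Proofs of the main theorems}
We will use the convexity inequality
\begin{equation}\label{eq:subgradient}
\Phi_n(h')-\Phi_n(h)\ge(h'-h)N_{n+1}(h),
\end{equation}
which holds for all $h,h'$ and at every temperature.

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
Choose a power of two $T_0$ with $2T_0^\delta\le y_0S_{T_0}$. For all sufficiently negative $h_0$ we have $\Phi_\ell(h_0)\le1$ for $\ell\le T_0$. The criterion then holds at $(h_0,T_0)$. Hence $h_c$ is finite, and we may fix such an $h_0\le h_c-1$. By continuity, $g(h_c)=g$. So \eqref{eq:fekete} and \eqref{eq:excmean} give
\begin{equation}\label{eq:critupper}
\Phi_n(h_c)\le C_*S_n\qquad\text{for all }n.
\end{equation}

Fix $s\in(0,1)$ with $sC_*\le y_0/2$, and a power of two $K$ with $11K^{\delta-\eta}\le1/2$. Suppose that the criterion holds at $(h,T)$, where $h<h_c$. Let $h'=h+s(h_c-h)$. By convexity and \eqref{eq:critupper}, $\Phi_\ell(h')\le\Phi_\ell(h)+sC_*S_\ell$ for every $\ell$. By Lemma~\ref{lem:criterion},
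\[
b_{KT}(h')\le11K^\delta y_0S_T+sC_*S_{KT}\le y_0S_{KT}.
\]
Thus the criterion holds at $(h',KT)$. By induction it holds at $(h_j,K^jT_0)$, where $h_c-h_j=(1-s)^j(h_c-h_0)$. Consequently $\sup_n\Phi_n(h_j)\ls K^{j/2}$. By monotonicity in $h$,
\begin{equation}\label{eq:susceptibility}
\sup_n\Phi_n(h_c-\e)\le C\e^{-C}\qquad\text{for }0<\e\le1.
\end{equation}
Together with \eqref{eq:subgradient} for $h'=(h+h_c)/2$, this proves (i).

For (ii) we may assume $k\ge6$. Choose a power of two $T\in(k/6,k/3]$. The blocks of $\mathcal J(n-1,T)$ cover $\lb k,n-k\rb$. By (i), $b_\ell/S_\ell\le C_h\ell^{\delta-\eta}$. Lemmas~\ref{lem:order} and~\ref{lem:middle} therefore bound the probability in (ii) by
\[
C_h\sum_{j\ge0}(2^jT)^{(\delta-\eta)/5}\le C_hk^{-c}.
\]

For (iii), recall that $w_n\asymp\sqrt{n\sigma_n}$. Fix $k$. Outside the event in (ii), the midpoint belongs to an excursion from a time $a<k$ to a time $b>n-k$. There are at most $k^2$ such pairs. It thus suffices to prove (iii) for the excursion measure on $[a,b]$, with $a$ and $n-b$ fixed, and then let $k\to\infty$.

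For this measure, the upper bound on the midpoint follows from Lemmas~\ref{lem:uniform} and~\ref{lem:confine}. For the lower bound, fix $\e>0$ and take a power of two $\ell\in[\e n,2\e n)$. Apply Theorem~\ref{thm:repel} on $[a,b]$. Outside an event of probability $C\e^{1/8}$, the excursion measure of $\{\pi_{\lfloor n/2\rfloor}\le w_\ell\}$ is at most $w_\ell e^{-\beta S_\ell}$, read as $0$ if $\beta=\infty$. This tends to $0$ as $n\to\infty$, and $w_\ell\gs\e w_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
For every power of two $T$ we have $b_T(h_c)\ge y_0S_T$. Otherwise, by continuity, the criterion would hold at some $h>h_c$, and this would force $g(h)=g$. By \eqref{eq:critupper},
\[
(T/\ell)^\delta(1+\Phi_\ell(h_c))\le C(\ell/T)^{\eta-\delta}S_T.
\]
So the maximum defining $b_T(h_c)$ is attained at some $\ell\in[cT,T]$, and $1+\Phi_\ell(h_c)\ge cS_T$ there.

Given $n$ and a large integer $K$, take $T\in[Kn,2Kn)$. Split $\lb1,\ell\rb$ into blocks of length $n$ and one shorter block. Subadditivity and \eqref{eq:critupper} give
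\[
cK^\eta S_n\le1+\Phi_\ell(h_c)\le2K\Phi_n(h_c)+CS_n.
\]
Fixing $K$ large, we obtain $\Phi_n(h_c)\ge c_*S_n$. With \eqref{eq:critupper} and Theorem~\ref{thm:regular}, this proves the first half of (i).

By \eqref{eq:subgradient} and \eqref{eq:susceptibility}, for $0<\e\le1$,
\[
\e N_{n+1}(h_c)\ge\Phi_n(h_c)-\Phi_n(h_c-\e)\ge c_*S_n-C\e^{-C}.
\]
For large $n$, choose $\e$ so that the last term equals $c_*S_n/2$. This gives $N_{n+1}(h_c)\gs S_n^{1+a}$ for a constant $a>0$, which completes (i).

For (ii), let $h=h_c+\e$ with $0<\e\le1$. By \eqref{eq:fekete}, \eqref{eq:excmean} and \eqref{eq:subgradient}, for large $n$,
\[
(n+1)(g(h)-g)\ge\Phi_n(h)-CS_n\ge\e N_{n+1}(h_c)-CS_n\ge S_n(c\e S_n^a-C).
\]
Since $S_n\ge n^\eta$, the right side is at least $1$ for $n=\lceil C'\e^{-1/(a\eta)}\rceil$, with $C'$ large. Hence $g(h)-g\gs\e^{1/(a\eta)}$. Finally, \eqref{eq:subgradient} gives $\e N_{n+1}(h)\ge\Phi_n(h)-\Phi_n(h_c)$. Therefore $\liminf N_n(h)/n\ge(g(h)-g)/\e$.
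\end{proof}

\end{document}
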